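\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\bm}{\mathbf m}
\newcommand{\ba}{\mathbf a}

\begin{document}

\title{Skein algebras and quantized Coulomb branches in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

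\begin{abstract}
We prove that, for generic $q$, the quantized $K$-theoretic Coulomb branch of every conformal quiver of finite or affine type $A$ is a relative skein algebra of a sphere or a torus. This extends to all $\SL_n$ the relationship that Allegretti and Shan proposed for $\SL_2$. It follows that mapping class groups act on these Coulomb branches, as S-duality predicts. We also realize the $\GL_n$-skein algebra of a sphere with three or more holes as a commutant inside a Coulomb branch, which is a form of Argyres--Seiberg--Gaiotto duality.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The skein algebra of an oriented surface is spanned by graphs in the thickened surface, coloured by representations of a quantum group. It quantizes the character variety and carries an evident action of the mapping class group. The quantized $K$-theoretic Coulomb branch of Braverman, Finkelberg, and Nakajima~\cite{BFN18} is a convolution algebra attached to a group and a representation, and no surface appears in its definition. The physics of class~S predicts that these two constructions describe the same algebra of line operators~\cite{G,GMN}.

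For $\SL_2$, Allegretti and Shan~\cite{AS} made this a precise conjecture in genus at most one and proved it for three small surfaces. Allegretti, Kim, and Shan~\cite{AKS} then proved it in genus zero. One of the questions raised in~\cite{AS} is what happens in higher rank. There the multicurve basis and the presentations used for $\SL_2$ are unavailable, and most theories of class~S have no description by a gauge group and a representation.

In this paper, we prove the prediction in every rank for the theories from which Gaiotto's construction starts, namely those given by linear and cyclic quivers. We then recover the skein algebras of spheres with arbitrarily many holes from these Coulomb branches.

\subsection{The two algebras}

A framed linear or cyclic quiver with gauge ranks $d_i$ is \emph{conformal} if the framing at each node has rank $2d_i-d_{i-1}-d_{i+1}$. Fix $n\geq2$. The \emph{type} of a puncture is a partition of $n$, recording the multiplicities of the eigenvalues of the monodromy. A puncture of type $(1,n-1)$ is \emph{simple}. We attach conformal quivers to two kinds of punctured surface $\Sigma$.

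\smallskip
\emph{Genus zero.} Here $\Sigma$ is a sphere with $k$ simple punctures and two punctures of types $\bm$ and $\bm'$, where $\max\bm+\max\bm'\leq k$. The quiver is linear with nodes $1,\dots,k-1$, and
\begin{equation}\label{eq:ranks}
d_i=\min(d_i',d_{k-i}''),\qquad d_i'=\sum_a\min(m_a,i),\qquad d_i''=\sum_b\min(m_b',i).
\end{equation}

\emph{Genus one.} Here $\Sigma$ is a torus with $k\geq1$ simple punctures. The quiver is cyclic with $k$ nodes of rank $n$ and no framing.

\smallskip
Every conformal linear or cyclic quiver with $\max d_i=n$ arises in this way. In the linear case, the increments of the concave sequence $(d_i)$ on the two sides of a maximum give the transposes of $\bm$ and $\bm'$.

The quiver determines a gauge group $G=\prod_i\GL_{d_i}$, a representation $N$, and a flavor torus $F$. We consider the quantized Coulomb branches
\[
\cA=K^{(G\times F)_{\mathcal O}\rtimes\C^*}(\mathcal R_{G,N}),\qquad
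\cA_{\SL}=K^{(G\times F)_{\mathcal O}\rtimes\C^*}(\mathcal R_{G',N}),\qquad G'=\prod_i\SL_{d_i},
\]
with scalars extended to a ring $\Bbbk$. In genus zero, $\Bbbk=\C(q)[z^{\pm1}]$, where $z$ stands for all the flavor parameters. In genus one there is a single flavor parameter $t$, and $\Bbbk=\C(q,t)$. The algebra $\cA$ is graded by $\pi_1(G)$, and $\cA_{\SL}$ is its degree zero part.

On the other side, we have the relative skein algebra $\Sk_{\SL_n}(\Sigma)$. We also use a $\GL_n$-skein algebra $\Sk(\Sigma)$ in which strands may end at the simple punctures. Both are defined in Section~\ref{sec:skein}.

\subsection{Summary of the main results}

In genus one, let $\Z_n$ act on $\Sk_{\SL_n}(\Sigma)$ through the intersection number modulo $n$ with a nonseparating curve. To compare parameters, we pass to a ring $\Bbbk'$ obtained by adjoining $n$th roots of $q$ and of determinant characters (Section~\ref{sec:SL}).

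\begin{theorem}\label{thm:SL}
For every $n$ and every surface $\Sigma$ as above, there is an isomorphism of $\Bbbk'$-algebras
\[
\Sk_{\SL_n}(\Sigma)\cong\cA_{\SL}\quad\text{in genus zero},\qquad
\Sk_{\SL_n}(\Sigma)^{\Z_n}\cong\cA_{\SL}\quad\text{in genus one}.
\]
\end{theorem}

We deduce this from a description of the whole algebra $\cA$. Let $\cA^{\tw}$ be its twist by the Euler form of the quiver: the product of elements of degrees $\ba$ and $\mathbf b$ is multiplied by $q^{\sum_i a_i(b_i-b_{i-1})}$.

\begin{theorem}\label{thm:GL}
There is an isomorphism of graded $\Bbbk$-algebras $\Sk(\Sigma)\cong\cA^{\tw}$. It sends the curves separating consecutive simple punctures to characters of $G$, and explicit webs to the dressed minuscule monopole operators.
\end{theorem}

Thus $\Sk(\Sigma)$ is a domain, and up to the twist and an extension of scalars it is a Grothendieck ring of equivariant coherent sheaves. In the other direction, the Coulomb branch acquires symmetries that are invisible in its definition.

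\begin{corollary}\label{cor:S}
The group of mapping classes of $\Sigma$ that permute the simple punctures, together with chosen tangent directions, and fix the other punctures acts on $\cA^{\tw}$ by algebra automorphisms. In genus one, one of these automorphisms takes the Wilson operator of $\Lambda^a\C^n$ at a given node to a scalar multiple of the 't~Hooft operator of charge $(\varpi_a,\dots,\varpi_a)$, for every $a$.
\end{corollary}

A sphere with three punctures of type $(1^n)$ corresponds to Gaiotto's theory $T_n$, which is not among our quiver theories when $n\geq3$. Argyres and Seiberg~\cite{ArS} and Gaiotto~\cite{G} found it inside a quiver theory by bringing simple punctures together. Our last result carries this out for skein algebras.

\begin{theorem}\label{thm:full}
Let $b\geq1$. Let $\Sk'$ be the $\GL_n$-skein algebra of a sphere with $b+2$ holes, with the eigenvalues of the monodromy around two of the holes adjoined. Then $\Sk'$ is isomorphic to the commutant of an explicit set of Wilson and monopole operators in the Coulomb branch $\cA$ with $k=bn$ and $\bm=\bm'=(1^n)$.
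\end{theorem}

The proof of Theorem~\ref{thm:GL} has two parts. We first let $\Sk(\Sigma)$ act on the skein module of a handlebody and find webs that act by monopole operators. We then show that the skein algebra contains nothing else. For this we introduce a subalgebra of \emph{positive} tangles, which wind in one direction only. Its graded pieces are finite-dimensional. Setting $q=1$ bounds their dimensions by a Hilbert series, and this series turns out to be the monopole formula. No presentation of either algebra is needed.

\subsection{Earlier work and remaining questions}

For $n=2$ in genus zero, Theorem~\ref{thm:SL} is the generic form of the theorem of~\cite{AKS}, which holds over $\C[q^{\pm1/2}]$. Dualities for the once-punctured torus with $n=2$ are studied in~\cite{AS2}; see also~\cite{GuL}. In genus one with $k=1$, the algebra $\cA$ is the spherical double affine Hecke algebra~\cite{VV,BEF}, and Theorem~\ref{thm:GL} is a skein version of Wen's quantum Harish-Chandra isomorphism~\cite{Wen}. For the classical limit of the cyclic case, see~\cite{BEF,AH}. Minuscule 't~Hooft operators were matched with Verlinde operators in the physics papers~\cite{GLF,IOT}. Other related results are the comparison of annular webs with $K$-theory by Cautis and Kamnitzer~\cite{CK} and the gluing theorem for quantum cluster varieties of Schrader and Shapiro~\cite{SS}.

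Several ingredients are borrowed. The use of a handlebody to produce difference operators follows~\cite{DS,AKS}, and on the torus it goes back to Etingof and Kirillov~\cite{EK}. Arcs ending at punctures appear for $\SL_2$ in~\cite{RY}. The generation argument in Lemma~\ref{lem:positive} is that of~\cite{FT19b,Wee}. The matrix used in Section~\ref{sec:sphere} is the classical form of Olshanski's homomorphism~\cite{O}, and the equations in Section~\ref{sec:torus} are the chainsaw equations of Finkelberg and Rybnikov~\cite{FR}.

Throughout, $q$ is an indeterminate, and in genus one so is $t$. We do not treat integral forms, irregular singularities, or genus greater than one. Nor do we decide whether the action in Corollary~\ref{cor:S} preserves the canonical basis of Cautis and Williams~\cite{CW}.

\section{Relative skein algebras}\label{sec:skein}

In this section, we define the skein algebras and construct a representation with a basis of Gelfand--Tsetlin type.

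\subsection{Punctures and local relations}

Let $V_\nu$ be the simple $U_q(\mathfrak{gl}_n)$-module with dominant highest weight $\nu\in\Z^n$, and put $|\nu|=\sum_r\nu_r$. We write $V$ for the vector representation, $S^m\subset V^{\otimes m}$ for its symmetric power, and $S=\bigoplus_mS^m$. The braiding on $V\otimes V$ has eigenvalues $q$ and $-q^{-1}$. The ribbon twist on $V_\nu$ is $\theta_\nu=q^{\sum_r\nu_r(\nu_r+n+1-2r)}$. We put $[m]=(q^m-q^{-m})/(q-q^{-1})$.

By a \emph{graph} we mean a ribbon graph in $\Sigma\times[0,1]$ whose edges are coloured by finite-dimensional modules and whose coupons are coloured by intertwiners. A \emph{tangle} has no coupons and all edges coloured by $V$. A graph in a ball is evaluated by the Reshetikhin--Turaev functor~\cite{RT}. Over each puncture we place a fixed vertical line, oriented downward unless stated otherwise.

The line over a puncture of type $\bm$ may be coloured by any $V_\nu$ such that $\nu$ is constant on consecutive blocks of sizes $m_1,m_2,\dots$. The \emph{parameters} of the puncture are the functions $q^{2\nu_r}$ of the colour, one for each block. Graphs avoid this line.

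For $\GL_n$ we treat the $k$ simple punctures differently. Each has a chosen tangent direction, called north. Its line is coloured by $S$ and has no parameter. A strand coloured by $V$ may arrive from the south and end on the line, with coupon the symmetrizer $S^m\otimes V\to S^{m+1}$. It may also leave the line to the north, with coupon $q^m-q^{-m}$ times the inclusion $S^m\to V\otimes S^{m-1}$. Endpoints on one line have distinct heights.

\begin{definition}
Consider a linear combination of graphs that agree outside a ball, where the ball meets the lines in at most one unknotted segment. The coefficients may be Laurent polynomials in the parameters of that line. The combination is a \emph{local relation} if its part in the ball evaluates to zero for every allowed colour of the line. The algebra $\Sk(\Sigma)$ is spanned over $\Bbbk$ by isotopy classes of graphs, modulo local relations. The product $x\cdot y$ places $x$ above $y$.

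The algebra $\Sk_{\SL_n}(\Sigma)$ is defined in the same way from $U_q(\mathfrak{sl}_n)$, over the ring generated by $\C(q^{1/n})$, the parameters, and their inverses. Here no strand ends on a line, the simple lines have colours $S^m$, and the parameters of every puncture are the functions $q^{2(\nu_r-|\nu|/n)}$.
\end{definition}

In particular, in $\Sk_{\SL_n}(\Sigma)$ a loop around a puncture equals a character evaluated at the parameters, as in~\cite{AS}.

\subsection{The surfaces}\label{sec:surfaces}

Take the annulus $[0,k]\times\mathbb R/\Z$ with coordinates $s_1$ pointing east and $s_2$ pointing north. Orient it by $ds_2\wedge ds_1$. The simple punctures are $p_i=(i-\frac12,\frac12)$. Let $\gamma_i$ be the circle $s_1=i$, oriented northward, and let $o_i=(i,0)$. We use the following paths, with the blackboard framing:
\begin{itemize}
\item $X_i$ is the loop $\gamma_i$ based at $o_i$, and $B_i$ is the segment from $o_{i-1}$ to $o_i$;
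\item $\xi_i$ runs from $(i-1,0)$ to $p_i$, and $\eta_i$ runs from $p_i$ to $(i,1)$.
\end{itemize}
Paths are composed from right to left.

In genus zero, we cap the western and eastern ends with disks containing the punctures of types $\bm$ and $\bm'$. The line over the eastern puncture is oriented upward. The variables $z$ are the parameters of these two punctures, rescaled by powers of $q$ specified in Lemma~\ref{lem:norm}. We put $\K=\C(q)$.

In genus one, we join the two ends by an annulus. For $\GL_n$, this annulus contains an auxiliary puncture of type $(n)$, with colours $\det^{-l}$ and parameter $t=q^{2l}$. Its only effect is the scalar relation $X_k=tX_0$. We put $\K=\C(q,t)$.

We grade $\Sk(\Sigma)$ by the net number of eastward crossings of each $\gamma_i$, where an edge coloured by $V_\nu$ counts $|\nu|$ times.

\begin{lemma}\label{lem:puncture}
Near a simple puncture, let $\xi$ be a strand ending on the line and $\eta$ a strand leaving it. Let $\beta^+$ and $\beta^-$ be northward strands passing to the east and to the west of the line. Then
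\begin{equation}\label{eq:puncture}
\eta\cdot\xi=\beta^+-\beta^-,\qquad \xi\cdot\eta=q\beta^+-q^{-1}\beta^-.
\end{equation}
A positive crossing of two strands that both end, or both begin, at consecutive heights acts by $q$.
\end{lemma}

\begin{proof}
The last statement is clear from the coupons. The four pictures in~\eqref{eq:puncture} are maps $S^m\otimes V\to V\otimes S^m$ between submodules of $V^{\otimes(m+1)}$. If $T_l$ is the braiding of factors $l$ and $l+1$, then $\beta^\pm=T_1^{\pm1}\cdots T_m^{\pm1}$, so
\[
\beta^+-\beta^-=(q-q^{-1})\sum_{j=1}^mT_1\cdots T_{j-1}T_{j+1}^{-1}\cdots T_m^{-1}.
\]
Compose with the symmetrizer $1\otimes\mathrm{sym}_m$, which does not change the left side. The $j$th term becomes $q^{2j-m-1}(1\otimes\mathrm{sym}_m)$. The total is $(q^m-q^{-m})(1\otimes\mathrm{sym}_m)=\eta\cdot\xi$.

The double braiding is $q^{2m}$ on $S^{m+1}\subset S^m\otimes V$ and $q^{-2}$ on its complement. Hence $q\beta^+-q^{-1}\beta^-=(q^{m+1}-q^{-m-1})\,\mathrm{sym}_{m+1}=\xi\cdot\eta$.
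\end{proof}

\subsection{A representation of the skein algebra}\label{sec:rep}

Write $\nu\prec\nu'$ if $\nu_1'\geq\nu_1\geq\nu_2'\geq\dots\geq\nu_n'\geq\nu_n$. A \emph{pattern} is a chain $\boldsymbol\nu=(\nu^0\prec\dots\prec\nu^k)$. In genus zero we require $\nu^0$ and $\nu^k$ to have types $\bm$ and $\bm'$. In genus one we require $\nu^k=\nu^0+(l,\dots,l)$ for some $l$. By the Pieri rule,
\[
L_{\boldsymbol\nu}=\bigotimes_{i=1}^k\Hom(S\otimes V_{\nu^{i-1}},V_{\nu^i})
\]
is a line. Fill $\Sigma$ by the handlebody in which all $\gamma_i$ bound disks. By semisimplicity, its skein module with the punctures as marked points, summed over their colours, is $\mathcal V=\bigoplus_{\boldsymbol\nu}L_{\boldsymbol\nu}$. Graphs act on $\mathcal V$ by stacking. Define functions on patterns by
\[
w_{i,r}=\theta_{\nu^i+\epsilon_r}/\theta_{\nu^i}=q^{2\nu^i_r+n+2-2r}.
\]
By the Hopf link formula, $\gamma_i$ coloured by a module $U$ acts by the character of $U$ evaluated at $(q^{-1}w_{i,r})_r$.

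In genus zero, a block $\{\alpha+1,\dots,\alpha+m\}$ of $\nu^0$ forces $\nu^i_r=\nu^0_r$ for $\alpha+i<r\leq\alpha+m$. A block $\{\alpha+1,\dots,\alpha+m\}$ of $\nu^k$ forces $\nu^{k-i}_r=\nu^k_r$ for $\alpha<r\leq\alpha+m-i$. We call these entries \emph{frozen} and the others \emph{free}. Row $i$ has $d_i$ free entries. As coordinates on patterns, we take the free entries and the values of the blocks. In genus one all entries are free, and the coordinates are $l$ and the entries of $\nu^1,\dots,\nu^k$.

\begin{lemma}\label{lem:cone}
In these coordinates, the patterns are the lattice points of a cone with nonempty interior.
\end{lemma}

\begin{proof}
In genus one, take the gaps of $\nu^0$ larger than $l$ and take $0<\nu^1_r-\nu^0_r<\dots<\nu^k_r-\nu^0_r=l$.

In genus zero, row $c=\max\bm$ has no frozen entries. Choose it strictly decreasing. Suppose that row $i\leq c$ has been chosen, and that its only coincidences are among the frozen entries of a single block. For each block of size greater than $i$, its frozen entries in row $i-1$ are now determined, and they satisfy the interlacing inequalities. Every other entry of row $i-1$ ranges over an interval with nonempty interior, and choosing it in the interior continues the induction. The rows $i>c$ are treated in the same way.
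\end{proof}

Consider the operators on $\mathcal V$ that are finite sums of \emph{components}, each sending every $L_{\boldsymbol\nu}$ to $L_{\boldsymbol\nu+\lambda}$ for a fixed shift $\lambda$. Let $\mathcal E$ be the quotient of this algebra by the ideal of operators that kill $L_{\boldsymbol\nu}$ for all $\boldsymbol\nu$ outside finitely many affine hyperplanes. Computing in $\mathcal E$ means computing on generic patterns. By Lemma~\ref{lem:cone}, the ring $\Bbbk[w^{\pm1}]$ of Laurent polynomials in the free $w_{i,r}$ embeds in $\mathcal E$. We obtain a homomorphism
\[
\rho:\Sk(\Sigma)\to\mathcal E.
\]

\section{Quantized $K$-theoretic Coulomb branches}

In this section, we recall the description of $\cA$ by difference operators and study a graded subalgebra.

\subsection{Difference operators}

Let $N=\bigoplus_i\Hom(\C^{d_{i-1}},\C^{d_i})\oplus\bigoplus_i\Hom(U_i,\C^{d_i})$. In genus zero, each part $m_a$ of $\bm$ contributes a line to $U_{m_a}$, and each part $m_b'$ of $\bm'$ contributes a line to $U_{k-m_b'}$. The torus $F$ scales these lines with characters $z$, and we put $\phi_i(u)=\prod(u-z)$, the product over the lines in $U_i$. In genus one, $\phi_i=1$ and $F=\C^*$ scales one arrow. There we identify the nodes $0$ and $k$ and put $w_{0,r}=t^{-1}w_{k,r}$.

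We index the coordinates $w_{i,r}$ on the maximal torus of $\GL_{d_i}$ by the free entries of row $i$. Localize $\Bbbk[w^{\pm1}]$ at all $w_{i,r}-cw'$, where $w'$ is another such coordinate or one of the $z$, and $c$ is a Laurent monomial in $q$ and $t$. Let $\mathcal D$ be obtained from this ring by adjoining commuting shifts $D^\lambda$, for $\lambda$ a coweight of $G$, with $w_{i,r}D^\lambda=q^{2\lambda_{i,r}}D^\lambda w_{i,r}$. Coefficients are written to the right of the shifts. Put
\[
\mathsf e_\lambda=\prod_i\frac{\displaystyle\prod_{r,s}\ \prod_{0\leq j<\lambda_{i,s}-\lambda_{i-1,r}}(q^{2j+1}w_{i,s}-q^{-1}w_{i-1,r})\ \prod_s\prod_{0\leq j<\lambda_{i,s}}\phi_i(q^{2j}w_{i,s})}{\displaystyle\prod_{r,s}\ \prod_{0\leq j<\lambda_{i,s}-\lambda_{i,r}}(q^{2j}w_{i,s}-w_{i,r})}.
\]
Let $W$ be the Weyl group of $G$. We need only the following facts about $\cA$, which come from localization and the filtration by $G_{\mathcal O}$-orbits.

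\begin{proposition}[{\cite[Sections 5 and 6]{BFN18}, \cite[Section 8]{FT19a}, \cite[Section 4]{FT19b}}]\label{prop:BFN}
The algebra $\cA$ embeds in $\mathcal D^W$, with the following properties.
\begin{enumerate}
\item If $\lambda$ is maximal among the dominant coweights for which $D^\lambda$ occurs in $x\in\cA$, then its coefficient lies in $\mathsf e_\lambda\Bbbk[w^{\pm1}]^{W_\lambda}$.
\item If $\lambda$ is minuscule or central and $f\in\Bbbk[w^{\pm1}]^{W_\lambda}$, then $\sum_{\sigma\in W/W_\lambda}\sigma(D^\lambda\mathsf e_\lambda f)\in\cA$.
\end{enumerate}
\end{proposition}

Relative to~\cite{AS}, we have inverted the shifts, rescaled the variables by powers of $q$, and absorbed monomials into $f$. The $\pi_1(G)$-degree of $D^\lambda$ is $(\sum_r\lambda_{i,r})_i$, and we define $\mathcal D^{\tw}$ by the same twist as $\cA^{\tw}$.

\subsection{Monopole operators}

Let $I=(I_i)$ be a tuple of sets of free indices, let $\epsilon_I$ be its indicator vector, and let $a_i=|I_i|$. In genus zero, $a_0=a_k=0$. Put
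\[
\mathsf M_I=(-1)^{\sum_i\binom{a_i}2}D^{\epsilon_I}\mathsf e_{\epsilon_I},\qquad \overline{\mathsf M}_I=D^{-\epsilon_I}\mathsf e_{-\epsilon_I}.
\]
The \emph{dressed minuscule monopole operators} are
\[
E_\ba[f]=\sum_{|I_i|=a_i}\mathsf M_If(w_I),\qquad F_\ba[f]=\sum_{|I_i|=a_i}\overline{\mathsf M}_If(w_I),
\]
where $f$ is a Laurent polynomial in $a_i$ variables at each node $i$, symmetric in each group.

Suppose that $I$ and $J$ are disjoint. Then $\mathsf M_I\mathsf M_J$ and $\mathsf M_{I\sqcup J}$ differ only in the factors involving one index from $I$ and one from $J$. Collecting these gives the following identity in $\mathcal D^{\tw}$:
\begin{equation}\label{eq:product}
\mathsf M_I\mathsf M_J=\mathsf M_{I\sqcup J}\prod_i\frac{\displaystyle\prod_{r\in I_{i-1},\,s\in J_i}(qw_{i,s}-q^{-1}w_{i-1,r})\prod_{r\in J_{i-1},\,s\in I_i}(w_{i,s}-w_{i-1,r})}{\displaystyle\prod_{r\in J_i,\,s\in I_i}(w_{i,s}-w_{i,r})(q^{-1}w_{i,s}-qw_{i,r})}.
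\end{equation}
The $\overline{\mathsf M}_I$ satisfy the \emph{mirror} identity, in which $q$ is replaced by $q^{-1}$ and $i-1$ by $i+1$, up to a factor in $\pm q^\Z$ that depends only on the cardinalities.

\subsection{The positive part}

Grade $\mathcal D$ by $\deg w_{i,r}=\deg z=1$ and $\deg D^\lambda=\sum_{i,r}(d_{i+1}-d_i)\lambda_{i,r}$. By conformality, $D^\lambda\mathsf e_\lambda$ has degree
\[
h(\lambda)=\tfrac12\sum_{\chi\text{ weight of }N}|\chi(\lambda)|-\sum_{\alpha>0}|\alpha(\lambda)|.
\]
In particular, $h(\pm\epsilon_I)=\frac12\sum_i(a_i-a_{i-1})^2$. In genus one we use the bidegree whose second entry is $|\lambda|=\sum\lambda_{i,r}$.

Let $\cA^+\subset\cA^{\tw}$ consist of the elements whose coefficients have no pole along any of the hyperplanes $w_{i,r}=0$ and $z=0$. In genus one we also require that only shifts $\lambda$ with all $\lambda_{i,r}\geq0$ occur. Let $p_\lambda(\tau)$ be the Hilbert series of $\C[w]^{W_\lambda}$, and let $\#z$ be the number of variables $z$.

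\begin{lemma}\label{lem:positive}
The $\K$-algebra $\cA^+$ is generated by the $z$, the ring $\K[w]^W$, and the $E_\ba[f]$ with $f$ a polynomial, together in genus zero with the $F_\ba[f]$ with $f$ a polynomial. Its Hilbert series is
\begin{equation}\label{eq:monopole}
\frac1{(1-\tau)^{\#z}}\sum_\lambda\tau^{h(\lambda)}p_\lambda(\tau)\quad\text{in genus zero},\qquad
\sum_{\lambda\geq0}\sigma^{|\lambda|}\tau^{h(\lambda)}p_\lambda(\tau)\quad\text{in genus one},
\end{equation}
where the sums are over dominant coweights.
\end{lemma}

\begin{proof}
For $\lambda$ dominant and $j\geq1$, let $I^j$ and $J^j$ be the sets of indices where $\lambda\geq j$ and $\lambda\leq-j$. Then $\lambda=\sum_j\epsilon_{I^j}-\sum_j\epsilon_{J^j}$, and no root or weight of $N$ takes opposite signs on two of the summands. Consider a product
\[
\cdots F_{|J^2|}[g_2]\,F_{|J^1|}[g_1]\cdots E_{|I^2|}[f_2]\,E_{|I^1|}[f_1]\,f_0
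\]
with homogeneous dressings and $f_0\in\K[w,z]^W$. Its dominant shifts are at most $\lambda$. Up to a factor in $\pm q^\Z$, the coefficient of $D^\lambda$ is $\mathsf e_\lambda f_0\prod_jf_j(w_{I^j})g_j(w_{J^j})$. The symmetric polynomials in all these sets of variables generate $\K[w,z]^{W_\lambda}$. So every element of $\mathsf e_\lambda\K[w,z]^{W_\lambda}$ is the leading coefficient of a combination of such products. By Proposition~\ref{prop:BFN}(1), every leading coefficient of an element of $\cA^+$ has this form. Induction on the dominance order proves both statements.
\end{proof}

Every element of $\cA^{\tw}$ can be moved into $\cA^+$ by multiplying it by a monomial in the units $z$, $\prod_rw_{i,r}$ and, in genus one, $D^{(1,\dots,1)}$.

\section{Monopole operators as webs}\label{sec:webs}

In this section, we embed $\mathcal D^{\tw}$ in $\mathcal E$ in such a way that the monopole operators come from graphs.

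\subsection{Strands crossing a curve}\label{sec:Hecke}

Suppose that a tangle crosses each $\gamma_i$ in $a_i$ eastward strands lying over $o_i$, numbered from the bottom. Its piece between $\gamma_{i-1}$ and $\gamma_i$ gives a map
\[
\Hom(S\otimes V_{\nu^{i-1}},V_{\nu^i})\to\Hom(S\otimes V_{\nu^{i-1}}\otimes V^{\otimes a_{i-1}},V_{\nu^i}\otimes V^{\otimes a_i}).
\]
The component of $\rho$ with shift $\lambda$ is obtained by contracting these maps over the multiplicity spaces $\Hom(V_{\nu^i+\lambda_i},V_{\nu^i}\otimes V^{\otimes a_i})$. It vanishes if $\lambda$ moves a frozen entry.

Fix $i$ and put $a=a_i$. Let $x_l$ send the $l$th strand once around $\gamma_i$ at its own height. It acts as the twist of $V_{\nu^i}\otimes V^{\otimes l}$ divided by the twist of $V_{\nu^i}\otimes V^{\otimes(l-1)}$. Thus the $x_l$ and the crossings $T_l$ give an action of the affine Hecke algebra, with $x_{l+1}=T_lx_lT_l$.

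For $\lambda_i=\epsilon_{I_i}$ and a generic pattern, the multiplicity space has dimension $a!$. The joint eigenvalues of $(x_1,\dots,x_a)$ are the orderings of $(w_{i,r})_{r\in I_i}$. The symmetrizing and antisymmetrizing idempotents $e_+$ and $e_-$ have rank one. Put
\[
\Delta=\prod_{l<m}(x_m-x_l),\qquad\Delta_\pm=\prod_{l<m}(q^{\pm1}x_m-q^{\mp1}x_l).
\]
For any function $f$ of the ordering, we have the standard formulas
\[
e_+fe_+=\frac1{[a]!}\sum_{\sigma\in\mathfrak S_a}\sigma\Bigl(f\frac{\Delta_+}{\Delta}\Bigr)e_+,\qquad e_-=\frac{\Delta_-e_+\Delta_-}{\Delta_+\Delta_-}.
\]
The first is Macdonald's formula for the symmetrizer. For the second, note that $\Delta_+\Delta_-$ is symmetric. The right side is idempotent by the first formula, and the Bernstein relation shows that each $T_l$ acts on it by $-q^{-1}$ from either side.

Let $\pi$ be the projector onto one ordering, and write $\Alt f=\sum_\sigma\operatorname{sgn}(\sigma)\sigma f$. The two formulas give
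\begin{equation}\label{eq:contract}
e_+f'e_-fe_+=\frac{\Alt f'}{\Delta}\,\frac{\Alt f}{\Delta}\,\frac{(\Delta\Delta_-)(\pi)}{[a]!}\;e_+\pi e_+,
\end{equation}
where $(\Delta\Delta_-)(\pi)$ is the value at that ordering.

\subsection{The webs}

We define two tangles between $\gamma_{i-1}$ and $\gamma_i$, each with $a$ strands entering and $b$ leaving. Put $c=\min(a,b)$. From bottom to top, $\Omega_{a,b}$ consists of $a$ copies of $\xi_i$ and then $b$ copies of $\eta_i$. The tangle $\Theta_{a,b}$ consists of
\[
\xi_i,\ \xi_iX_{i-1},\ \dots,\ \xi_iX_{i-1}^{a-c-1},\qquad c\text{ copies of }B_i,\qquad\eta_i,\ X_i\eta_i,\ \dots,\ X_i^{b-c-1}\eta_i.
\]
Let $\mathcal W_\ba[f]\in\Sk(\Sigma)$ be obtained by gluing the tangles $\Theta_{a_{i-1},a_i}$, inserting $e_-$ at each $\gamma_i$, and inserting $f$ evaluated at the operators $x_l$.

Now choose an ordering $\pi_i$ of each $I_i$. Let $\Omega_I\in\mathcal E$ be the operator of shift $\epsilon_I$ obtained by gluing the tangles $\Omega_{a_{i-1},a_i}$ and inserting the projectors $\pi_i$. Put
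\[
M_I=\Omega_I\prod_i\frac{(\Delta\Delta_-)(\pi_i)}{\prod_{r\in I_{i-1},\,s\in I_i}(w_{i,s}-w_{i-1,r})}.
\]
By Lemma~\ref{lem:puncture}, $\Omega_{a,b}$ absorbs $e_+$ on both sides. The product $(\Delta\Delta_-)(\pi)\,e_+\pi e_+$ equals $\Delta_+\Delta_-e_+/[a]!$, so $M_I$ does not depend on the orderings.

\begin{lemma}\label{lem:webs}
We have $\rho(\mathcal W_\ba[f])=\kappa_\ba\sum_{|I_i|=a_i}M_If(w_I)$ with $\kappa_\ba\in\C(q)^*$. The $M_I$ satisfy~\eqref{eq:product}.
\end{lemma}

\begin{proof}
Write $x_l$ and $y_l$ for the winding operators on the entering and leaving strands of one piece. At $p_i$ we have $\beta^+=X_iB_i$ and $\beta^-=B_iX_{i-1}$, so~\eqref{eq:puncture} reads
\begin{equation}\label{eq:local}
\eta\cdot\xi=(y-x)B,\qquad\xi\cdot\eta=(qy-q^{-1}x)B.
\end{equation}
Use the first relation to break each $B$ in $\Theta_{a,b}$. Then use both to move every $\xi$ below every $\eta$. On generic patterns this gives $\Theta_{a,b}=g\,\Omega_{a,b}$, where
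\[
g=\prod_{l\leq a-c}x_l^{l-1}\ \prod_{l>c}y_l^{l-c-1}\ \prod_{l\leq c}\frac1{y_l-x_{a-c+l}}\ \prod_{l<m\leq c}\frac{qy_l-q^{-1}x_{a-c+m}}{y_l-x_{a-c+m}}.
\]
We claim that
\begin{equation}\label{eq:Cauchy}
\Alt_x\Alt_yg=\pm[c]!\,\frac{\Delta(x)\Delta(y)}{\prod_{l,m}(y_l-x_m)}.
\end{equation}
Indeed, $g\prod_{l,m}(y_l-x_m)$ is a polynomial of degree $ab-c+\binom{|a-b|}2=\binom a2+\binom b2$. Its alternation is therefore a constant multiple of $\Delta(x)\Delta(y)$. To find the constant, multiply by $\prod_{l\leq c}(y_l-x_{a-c+l})$ and set $y_l=x_{a-c+l}$ for all $l\leq c$. The poles of $g$ form a triangular array. So only the terms that permute these $c$ pairs simultaneously, and the remaining variables among themselves, survive. Their sum is the Vandermonde determinant of the remaining variables times
\[
\sum_{\sigma\in\mathfrak S_c}\sigma\prod_{l<m}\frac{qy_l-q^{-1}y_m}{y_l-y_m}=[c]!.
\]
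The same operation turns the fraction in~\eqref{eq:Cauchy} into that Vandermonde determinant, up to sign. This proves the claim.

Because of the antisymmetrizers, only shifts $\epsilon_I$ occur in $\rho(\mathcal W_\ba[f])$. Apply~\eqref{eq:contract} at every $\gamma_i$ and~\eqref{eq:Cauchy} at every $p_i$. This gives the first statement, with $\kappa_\ba=\pm\prod_i[\min(a_{i-1},a_i)]!/[a_i]!$.

For the second, order $I_i\sqcup J_i$ with $J_i$ first. To pass from $\Omega_I\Omega_J$ to $\Omega_{I\sqcup J}$, we move the arcs $\xi$ belonging to $I$ below the arcs $\eta$ belonging to $J$. By~\eqref{eq:local},
\[
\Omega_I\Omega_J=\Omega_{I\sqcup J}\prod_i\prod_{r\in I_{i-1},\,s\in J_i}\frac{qw_{i,s}-q^{-1}w_{i-1,r}}{w_{i,s}-w_{i-1,r}}.
\]
Substituting the definition of $M_I$ gives~\eqref{eq:product}.
\end{proof}

In genus zero we also need westward webs $\overline{\mathcal W}_\ba[f]$, defined by reflecting the paths $B_i,\xi_i,\eta_i$ in the circle $s_1=i-\frac12$. The shifts are now $-\epsilon_I$. Northward winding is the inverse of the ratio of twists, so it has eigenvalues $q^{-2}w_{i,r}$ and satisfies $x_{l+1}=T_l^{-1}x_lT_l^{-1}$. The relations~\eqref{eq:puncture} become $\eta\cdot\xi=-(y-x)B$ and $\xi\cdot\eta=-(q^{-1}y-qx)B$. Hence the argument above applies with $q^{-1}$ in place of $q$. It gives operators $\overline M_I$ such that $\rho(\overline{\mathcal W}_\ba[f])$ is a nonzero multiple of $\sum_I\overline M_If(q^{-2}w_I)$. They satisfy the mirror of~\eqref{eq:product}, up to factors in $\pm q^\Z$ that depend only on cardinalities.

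\subsection{Comparison with the Coulomb branch}

We write $M_{i,r}$, $\mathsf M_{i,r}$, and so on when $I$ consists of the single index $r$ at the node $i$.

\begin{lemma}\label{lem:norm}
In genus zero, $\overline M_{i,r}M_{i,r}$ is the function $\overline{\mathsf M}_{i,r}\mathsf M_{i,r}$, up to a factor in $\pm q^\Z$ that depends only on $i$. Here the variable $z$ of a block $\{\alpha+1,\dots,\alpha+m\}$ is $q^{-2}w_{0,\alpha+m}$ at the western puncture and $w_{k,\alpha+1}$ at the eastern one.
\end{lemma}

\begin{proof}
Define $\mathcal U$ like $\mathcal V$, but with one more strand, coloured by $V$, leaving the handlebody at a point that slides along the segment $s_2=0$. Stacking arcs gives maps $\eta_i:\mathcal V\to\mathcal U$, $\xi_i:\mathcal U\to\mathcal V$, and $X_i:\mathcal U\to\mathcal U$. By~\eqref{eq:puncture}, $\eta_i\xi_i=X_i-X_{i-1}$.

Let $\mathcal U_{\boldsymbol\nu,i}\subset\mathcal U$ be obtained from $L_{\boldsymbol\nu}$ by replacing the $i$th factor with $\Hom(S\otimes V_{\nu^{i-1}},V_{\nu^i}\otimes V)$. It is stable under $X_{i-1}$ and $X_i$, and $\eta_i$ and $\xi_i$ map between it and the line $L_{\boldsymbol\nu}$. On this space, $X_i$ has the eigenvalues $w_{i,s}$ with $\nu^{i-1}\prec\nu^i+\epsilon_s$, and $X_{i-1}$ has the eigenvalues $q^{-2}w_{i-1,s}$ with $\nu^{i-1}-\epsilon_s\prec\nu^i$. The omitted indices come from the equalities $\nu^i_{s+1}=\nu^{i-1}_s$, and for these $w_{i,s+1}=q^{-2}w_{i-1,s}$. The determinant formula for a rank one perturbation therefore gives, on $L_{\boldsymbol\nu}$,
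\begin{equation}\label{eq:resolvent}
1+\xi_i(u-X_i)^{-1}\eta_i=\bigl(1-\xi_i(u-X_{i-1})^{-1}\eta_i\bigr)^{-1}=\prod_{s=1}^n\frac{u-q^{-2}w_{i-1,s}}{u-w_{i,s}}.
\end{equation}

Put $w=w_{i,r}(\boldsymbol\nu)$. The $w$-eigenline of $X_i$ in $\mathcal U_{\boldsymbol\nu,i}$ is also its $w$-eigenline in $\mathcal U_{\boldsymbol\nu+\epsilon_{i,r},i+1}$. In both, the colour of the core drops from $\nu^i+\epsilon_r$ to $\nu^i$ at the extra strand. Let $\pi$ be the projector onto this line. On the relevant patterns $M_{i,r}=\xi_{i+1}\pi\eta_i$ and $\overline M_{i,r}=\xi_i\pi\eta_{i+1}$. Since $\pi$ has rank one,
\[
\overline M_{i,r}M_{i,r}=(\xi_i\pi\eta_i)(\xi_{i+1}\pi\eta_{i+1})
=-\frac{\prod_s(w-q^{-2}w_{i-1,s})\prod_s(w-w_{i+1,s})}{\prod_{s\neq r}(w-w_{i,s})(w-q^{-2}w_{i,s})},
\]
where the two factors are residues of~\eqref{eq:resolvent} and $s$ runs over $1,\dots,n$.

The free indices give $\overline{\mathsf M}_{i,r}\mathsf M_{i,r}/\phi_i(w)$, up to $\pm q^\Z$. Let $P_i$ be the monic polynomial whose roots are the frozen $w_{i,s}$ of one block of size $m$. Up to a power of $q$, this block contributes
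\[
\frac{P_{i-1}(q^2w)P_{i+1}(w)}{P_i(w)P_i(q^2w)}.
\]
For a western block, $P_i(u)=\prod_{j=1}^{m-i}(u-q^{2j}z)$. The ratio is then a power of $q$, multiplied by $w-z$ if $i=m$. For an eastern block, $P_{k-i}(u)=\prod_{j=0}^{m-i-1}(u-q^{-2j}z)$, and the same holds with the factor $w-z$ at the node $k-m$. Together these factors give $\phi_i(w)$.
\end{proof}

\begin{proposition}\label{prop:embed}
The inclusion $\Bbbk[w^{\pm1}]\subset\mathcal E$ extends to an embedding $\mathcal D^{\tw}\subset\mathcal E$ with the following property. For homogeneous $f$, the operator $\rho(\mathcal W_\ba[f])$ is a nonzero scalar multiple of $E_\ba[f]$, and in genus zero $\rho(\overline{\mathcal W}_\ba[f])$ is a nonzero scalar multiple of $F_\ba[f]$.
\end{proposition}

\begin{proof}
Each binomial inverted in $\mathcal D$ vanishes on at most a hyperplane of patterns, so it is invertible in $\mathcal E$. The $M_{i,r}$ are also invertible. In genus zero this follows from Lemma~\ref{lem:norm}. In genus one, $\mathcal W_{(n,\dots,n)}[1]$ is a longitude coloured by $\det$, which is invertible. By Lemma~\ref{lem:webs}, its image is the product of all the $M_{i,r}$, in any order, times an invertible function.

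Over its coefficient ring, $\mathcal D^{\tw}$ is presented by the invertible generators $\mathsf M_{i,r}$, their action on coefficients, and their pairwise commutation relations. The last of these are consequences of~\eqref{eq:product}. By Lemma~\ref{lem:webs}, $\mathsf M_{i,r}\mapsto M_{i,r}$ therefore defines a homomorphism. It is injective because components with different shifts are independent. By~\eqref{eq:product} and induction, it sends $\mathsf M_I$ to $M_I$. By Lemma~\ref{lem:norm} and the mirror identity, it sends $\overline{\mathsf M}_I$ to $\overline M_I$ times a scalar that depends only on $\ba$.
\end{proof}

\section{Proofs of the main results}

In this section, we bound the size of the skein algebra and deduce the theorems stated in the introduction.

\subsection{Positive tangles}

Let $\Xi\subset\Sigma$ be the directed graph with edges $X_i,B_i,\xi_i,\eta_i$. In genus zero, we regard the union of the $B_i$ as a single vertex. In genus one, we regard the segment from $o_k$ to $o_0$ in the added annulus as a single vertex. Away from the edges $\xi_i$ and $\eta_i$, this graph cuts $\Sigma$ into once-punctured disks.

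A tangle is \emph{positive} if it lies over a regular neighborhood of $\Xi$ and, over each edge, consists of parallel strands running in the direction of that edge. Over the vertices other than the $p_i$ it is arbitrary. Its \emph{degree} is the number of strands over the edges $X_i$ and $\xi_i$. In genus one, its second degree is the number of strands over the edges $B_i$ and $\xi_i$.

Let $(R,\mathfrak m)$ be the local ring of $\C[q]$ at $q=1$ in genus zero, and of $\C[q,t]$ at $q=t=1$ in genus one. Its fraction field is $\K$, and the quantum integers are units in it. Let $\Sk^+_\ell\subset\Sk(\Sigma)$ be the $R$-span of the products of a monomial in $z$ and a positive tangle, of total degree or bidegree $\ell$. The external sum $\Sk^+=\bigoplus_\ell\Sk^+_\ell$ is a graded algebra. Put $\overline{\Sk}=\Sk^+/(\mathfrak m,z)$.

Let $\delta_i$ be the loop $\gamma_i$ coloured by $\det$. In genus one, let $\delta$ be the longitude $B_k\cdots B_1$ coloured by $\det$. These elements are invertible.

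\begin{lemma}\label{lem:tangles}
\begin{enumerate}
\item Each $\Sk^+_\ell$ is a finitely generated $R$-module.
\item Every element of $\Sk(\Sigma)$ lies in $\sum_\ell\K\Sk^+_\ell$ after multiplication by a monomial in $z$, the $\delta_i$, and $\delta$.
\item The class of a positive tangle in $\overline{\Sk}$ depends only on the collection of paths and cycles that it traces in $\Xi$. In particular, $\overline{\Sk}$ is commutative. Inside any path or cycle, one may substitute
\begin{equation}\label{eq:classical}
X_i-X_{i-1}=\eta_i\xi_i\quad\text{in genus zero},\qquad X_iB_i-B_iX_{i-1}=\eta_i\xi_i,\quad X_k=X_0\quad\text{in genus one}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The degree bounds the number of strands over each edge, so there are finitely many orders of the endpoints. Over a vertex, the HOMFLYPT relations reduce any tangle with given endpoints to a $\Z[q^{\pm1}]$-combination of finitely many.

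(2) Push a graph away from the punctures onto a neighborhood of $\Xi$, so that only its end segments lie over the $\xi_i$ and $\eta_i$. Over each remaining edge, fuse the strands into a sum of simple modules directed along the edge. Multiplying by high powers of the $\delta_i$ and $\delta$ makes all these modules polynomial, and so summands of tensor powers of $V$. What remains at a vertex is an intertwiner between tensor powers of $V$. By Schur--Weyl duality, it is a combination of braids.

(3) Changing a crossing or a framing over a vertex changes a positive tangle by an element of $\mathfrak m\Sk^+$. By Lemma~\ref{lem:puncture}, so does exchanging the heights of two endpoints. Up to isotopy, these moves connect any two positive tangles with the same paths and cycles. Finally, \eqref{eq:classical} is the reduction of~\eqref{eq:puncture} and of $X_k=tX_0$.
\end{proof}

The web $\mathcal W_\ba[f]$, for $f$ a homogeneous polynomial, lies in $\K\Sk^+_\ell$ with
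\[
\ell=\deg f+\sum_i\Bigl(\tbinom{|a_i-a_{i-1}|}2+\tfrac12|a_i-a_{i-1}|\Bigr)=\deg f+\tfrac12\sum_i(a_i-a_{i-1})^2.
\]
This is the degree of $E_\ba[f]$. In genus one the second degrees are both $\sum_ia_i$. The same holds for $\overline{\mathcal W}_\ba[f]$ in genus zero. The loops $\gamma_i$ coloured by exterior powers give the coefficients of $\prod_{r=1}^n(u-w_{i,r})$ in the correct degrees, and dividing by the frozen factors gives generators of $\K[w]^W$. Lemma~\ref{lem:positive} and Proposition~\ref{prop:embed} now show that
\begin{equation}\label{eq:lower}
\rho(\K\Sk^+_\ell)\supset\cA^+_\ell\qquad\text{for all }\ell.
\end{equation}

\subsection{The sphere}\label{sec:sphere}

Consider $k\times k$ matrices $g(u)=1+\sum_{j\geq1}g^{(j)}u^{-j}$. Let $C$ be the commutative ring generated by the entries of the $g^{(j)}$, placed in degree $j$, subject to two conditions: $\det g(u)=1$, and for $1\leq i<k$ every $i\times i$ minor of $g(u)$ is a polynomial in $u^{-1}$ of degree at most $d_i$. We use two known results.
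\begin{itemize}
\item The ring $C$ is reduced. It is the coordinate ring of the slice, at the base point of the affine Grassmannian of $\SL_k$, in the Schubert variety whose dominant coweight has coordinates $(d_i)$ in the simple coroots. This is the theorem of Kamnitzer, Muthiah, Weekes, and Yacobi~\cite{KMWY}; see~\cite[Section 2]{KWWY} for the equations.
\item This slice is the homological Coulomb branch of our quiver, and its Hilbert series for loop rotation is $\sum_\lambda\tau^{h(\lambda)}p_\lambda(\tau)$. See~\cite[Theorem 3.10 and the remarks following it]{BFN19} and~\cite{F}.
\end{itemize}

\begin{lemma}\label{lem:sphere}
In genus zero, there is a graded surjection $C\to\overline{\Sk}$. Consequently $\dim_\K\K\Sk^+_\ell\leq\dim_\K\cA^+_\ell$.
\end{lemma}

\begin{proof}
By~\eqref{eq:classical}, $\overline{\Sk}$ is generated by the cycles $\tr X_0^j$ and the paths $\xi_aX_0^j\eta_b$. For $j\geq1$, the cycles $\tr X_0^j$ and $\tr X_k^j$ are closed braids around the end punctures. They equal homogeneous polynomials in $z$ of degree $j$ over $R$, so they vanish in $\overline{\Sk}$. Hence $\overline{\Sk}$ is generated by the coefficients of the matrix
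\[
g(u)=1-\bigl(\xi_a(u-X_0)^{-1}\eta_b\bigr)_{a,b}.
\]
Since $X_k=X_0+\sum_a\eta_a\xi_a$, we have the formal identities
\[
g(u)^{-1}=1+\bigl(\xi_a(u-X_k)^{-1}\eta_b\bigr)_{a,b},\qquad\log\det g(u)=\sum_{j\geq1}\frac{\tr X_0^j-\tr X_k^j}{ju^j}=0.
\]

It remains to bound the minors. Place $i$ ascending strands beside the western line. Let $Y_l$ carry the $l$th strand once around the line and the preceding strands, in the direction of $X_0$. As in Section~\ref{sec:Hecke}, $Y_l$ is a ratio of twists. If the line is coloured by $V_\nu$, the image of $e_-$ splits into summands labelled by the dominant weights $\nu-\epsilon_I$ with $|I|=i$. On such a summand, $\prod_l(u-Y_l)$ acts by $\prod_{r\in I}(u-q^{-2}w_{0,r})$.

Dominance confines $I$ to the last $\min(m_a,i)$ positions of each block. Let $\Pi(u)$ be the product of $u-q^{-2}w_{0,r}$ over these $d_i'$ positions. Then the coefficients of the negative powers of $u$ in
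\[
\Pi(u)\prod_{l=1}^i(u-Y_l)^{-1}e_-
\]
are local relations. Attach arcs $\eta$ below the strands and arcs $\xi$ above them. We obtain homogeneous relations in $\Sk^+$. In $\overline{\Sk}$ they say that every $i\times i$ minor of $1-g(u)$ is a polynomial in $u^{-1}$ of degree at most $d_i'$. As $d_i'$ is nondecreasing in $i$, the same holds for the minors of $g(u)$.

The same argument at the eastern line bounds the minors of size $k-i$ of $g(u)^{-1}$ by $d_{k-i}''$. Up to sign these are the minors of size $i$ of $g(u)$, because $\det g(u)=1$. By~\eqref{eq:ranks}, $g(u)$ satisfies the relations of $C$. The inequality now follows from~\eqref{eq:monopole}, Lemma~\ref{lem:tangles}(1), and Nakayama's lemma.
\end{proof}

\subsection{The torus}\label{sec:torus}

Let $Y$ be the vector space of tuples $(X_i,B_i,\eta_i,\xi_i)_{i\in\Z/k}$, where $X_i$ and $B_i$ are $n\times n$ matrices, $\eta_i$ is a column, and $\xi_i$ is a row. The group $G=\GL_n^k$ acts by change of basis at the vertices $o_i$. Let $Z\subset Y$ be the subscheme defined by
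\[
X_iB_i-B_iX_{i-1}=\eta_i\xi_i,\qquad i\in\Z/k.
\]
Give $X_i$ bidegree $(1,0)$, give $B_i$ bidegree $(0,1)$, and give $\xi_i$ and $\eta_i$ bidegree $(\frac12,\frac12)$. On invariants, this agrees with the bidegree of tangles.

\begin{lemma}\label{lem:chainsaw}
The Hilbert series of $\C[Z]^G$ is $\sum_{\lambda\geq0}\sigma^{|\lambda|}\tau^{h(\lambda)}p_\lambda(\tau)$.
\end{lemma}

\begin{proof}
We first check that $Z$ is a complete intersection; compare~\cite{FR}. For fixed $(B,\eta)$, the equations form a linear map in $(X,\xi)$. The dual of its cokernel is the space of tuples $(A_i)$ with $B_iA_i=A_{i+1}B_{i+1}$ and $A_i\eta_i=0$. It suffices to show that the variety of such triples $(B,\eta,A)$ has dimension at most $kn^2+kn$. Indeed, the locus of $(B,\eta)$ where the corank is $c$ then has codimension at least $c$.

View $A$ as a representation of the opposite cyclic quiver. The equations on $B$ say that $B$ is conormal to the orbit of $A$. There are finitely many nilpotent representations of a given dimension. So the $A$ whose invertible part has dimension $(e,\dots,e)$ form finitely many families of orbits with at most $e$ parameters. The corresponding pairs $(A,B)$ have dimension at most $kn^2+e$. The conditions $A_i\eta_i=0$ leave at most $k(n-e)$ dimensions for $\eta$. The total is at most $kn^2+kn$, as required.

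The Koszul complex now computes the character of $\C[Z]$. Let $v_{i,r}$ be coordinates on the maximal torus of $G$. Put $x_r=(\sigma\tau)^{1/2}v_{i,r}$ and $y_s=(\sigma\tau)^{1/2}v_{i-1,s}^{-1}$. The arrows $B_i,\eta_i,\xi_i$ and the $i$th equation contribute the left side of Warnaar's identity~\cite[Theorem 1.1]{War}:
\[
\prod_r\frac1{(1-x_r)(1-y_r)}\prod_{r,s}\frac{1-x_ry_s}{1-\tau^{-1}x_ry_s}=\sum_{\lambda,\mu}\tau^{\sum_j\left(\binom{\lambda_j'}2+\binom{\mu_j'}2-\lambda_j'\mu_j'\right)}P_\lambda(x;\tau)P_\mu(y;\tau).
\]
Here $\lambda$ and $\mu$ are partitions, primes denote transposes, and $P_\lambda$ is the Hall--Littlewood polynomial. By homogeneity, the right side is
\[
\sum_{\lambda,\mu}\sigma^{(|\lambda|+|\mu|)/2}\,\tau^{\frac12\sum_j(\lambda_j'-\mu_j')^2}P_\lambda(v_i;\tau)P_\mu(v_{i-1}^{-1};\tau).
\]
The loop $X_i$ contributes $\prod_{r,s}(1-\tau v_{i,r}/v_{i,s})^{-1}$. By the orthogonality of Hall--Littlewood polynomials~\cite{Mac}, the integral over the unitary group of this factor times $P_\lambda(v_i;\tau)P_\mu(v_i^{-1};\tau)$ is $p_\lambda(\tau)$ if $\lambda=\mu$, and zero otherwise. Integrate at every vertex. The result is the stated series, because $h(\lambda)=\frac12\sum_{i,j}(\lambda_{i,j}'-\lambda_{i-1,j}')^2$ for $\lambda\geq0$.
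\end{proof}

\begin{lemma}\label{lem:torus}
In genus one, there is a bigraded surjection $\C[Z]^G\to\overline{\Sk}$. Consequently $\dim_\K\K\Sk^+_\ell\leq\dim_\K\cA^+_\ell$.
\end{lemma}

\begin{proof}
Fix how many times each arrow occurs. By Schur--Weyl duality, the corresponding part of $\C[Y]^G$ is spanned by the ways of joining heads to tails at each vertex. All relations come from permuting equal arrows and from the vanishing of the antisymmetrizer on $n+1$ strands at a vertex. Each way of joining defines an element of $\overline{\Sk}$ by Lemma~\ref{lem:tangles}(3). These elements satisfy the same relations, since $e_-=0$ on $V^{\otimes(n+1)}$. We get a surjection $\C[Y]^G\to\overline{\Sk}$.

By complete reducibility, the kernel of $\C[Y]^G\to\C[Z]^G$ is spanned by contractions in which one factor is an equation of $Z$. These map to zero by~\eqref{eq:classical}. The inequality follows from Lemma~\ref{lem:chainsaw}, equation~\eqref{eq:monopole}, and Nakayama's lemma.
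\end{proof}

\subsection{The isomorphism}

\begin{theorem}[Theorem~\ref{thm:GL}]
The homomorphism $\rho$ is an isomorphism from $\Sk(\Sigma)$ onto $\cA^{\tw}\subset\mathcal E$.
\end{theorem}

\begin{proof}
By~\eqref{eq:lower} and Lemmas~\ref{lem:sphere} and~\ref{lem:torus}, $\rho$ maps each finite-dimensional space $\K\Sk^+_\ell$ isomorphically onto $\cA^+_\ell$. It therefore maps $\sum_\ell\K\Sk^+_\ell$ isomorphically onto $\cA^+$. Up to units of $\Bbbk$, it sends $\delta_i$ to $\prod_rw_{i,r}$ and $\delta$ to $D^{(1,\dots,1)}$. By Lemma~\ref{lem:tangles}(2), $\rho$ is injective and its image lies in $\cA^{\tw}$. By the remark after Lemma~\ref{lem:positive}, the image is all of $\cA^{\tw}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:S}]
These mapping classes preserve the local relations, so they act on $\Sk(\Sigma)$. In genus one, some mapping class takes $\gamma_i$ to the longitude, since both curves are nonseparating. The longitude coloured by $\Lambda^aV$ is the web $\mathcal W_{(a,\dots,a)}[1]$.
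\end{proof}

\subsection{Special linear groups}\label{sec:SL}

Let $\Bbbk'$ be obtained from $\Bbbk$ by adjoining $q^{1/n}$ and the functions $\zeta_i^{\pm1}=q^{\pm2|\nu^i|/n}$ on patterns, for $0\leq i\leq k$. It contains the parameters of $\Sk_{\SL_n}(\Sigma)$. The $\delta_i$ are central in $\cA_{\SL}$, and we extend scalars along $\delta_i\mapsto\zeta_i^n$. Write $\mathcal S$ for $\Sk_{\SL_n}(\Sigma)\otimes\Bbbk'$ in genus zero, and for its $\Z_n$-invariants with respect to $\gamma_0$ in genus one.

\begin{theorem}[Theorem~\ref{thm:SL}]
There is an isomorphism $\cA_{\SL}\otimes_{\Bbbk[\delta_i^{\pm1}]}\Bbbk'\cong\mathcal S$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:GL}, $\cA_{\SL}$ is the part $\Sk^0$ of $\Sk(\Sigma)$ of degree zero for the grading of Section~\ref{sec:surfaces}. A graph in $\Sk^0$ has as many strands beginning as ending on each simple line. By Lemma~\ref{lem:puncture}, its part in a thin tube around the line can be replaced by a combination without endpoints that has the same evaluation. Two replacements differ by a local relation, and replacement takes local relations to local relations. So $\Sk^0$ is presented by graphs without endpoints and the local relations among them.

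Weighting an edge of colour $V_\nu$ by $|\nu|$ turns such a graph $\Gamma$ into a cycle in the punctured surface. Its class is $\sum_ic_i[\gamma_i]$ for unique integers $c_i$. Let $\operatorname{wr}(\Gamma)$ be the weighted writhe of a blackboard diagram. Restrict the colours to $U_q(\mathfrak{sl}_n)$ and put
\[
\Psi(\Gamma)=q^{\operatorname{wr}(\Gamma)/n}\prod_i\zeta_i^{c_i}\cdot\Gamma\in\mathcal S.
\]
The braidings of $V_\nu$ and $V_{\nu'}$ for $\mathfrak{gl}_n$ and $\mathfrak{sl}_n$ differ by $q^{|\nu||\nu'|/n}$. The first factor of $\Psi$ accounts for this difference at the crossings of $\Gamma$. The second accounts for it when $\Gamma$ winds around a line. Hence $\Psi$ respects local relations. At an end puncture one uses that shifting the colour by $(1,\dots,1)$ changes $\zeta_0$ or $\zeta_k$ and fixes the $\SL_n$ parameters, so the coefficient of each power of this variable is itself a relation. The $\gamma_i$ are disjoint, so the writhe is additive under stacking, and $\Psi$ is a homomorphism. It sends $\delta_i$ to $\zeta_i^n$.

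To see that $\Psi\otimes\Bbbk'$ is surjective, lift the colours of an $\SL_n$-graph to $\GL_n$. At the coupons the weights fail to balance by multiples of $n$ whose sum is zero. Correct this by adding edges coloured by powers of $\det$, which are invisible for $\SL_n$. In genus one, the lift of an invariant graph has degree divisible by $n$, and adding a power of $\delta$ makes the degree zero.

Finally, $\mathcal S$ acts on the $\SL_n$-skein module of the handlebody. This action shifts each $\nu^i$ by an element of the root lattice, so it lifts to $\mathcal V$ and gives a map $\mathcal S\to\mathcal E\otimes\C(q^{1/n})$. The same comparison of braidings shows that its composite with $\Psi$ is $\rho$. This map stays injective after extension to $\Bbbk'$. Indeed, $\Bbbk'$ is free over $\Bbbk[\delta_i^{\pm1}]$, and $\Bbbk[w^{\pm1}]$ is a Laurent polynomial ring over $\Bbbk[\delta_i^{\pm1}]$ in coordinates of patterns that are independent of those defining $\Bbbk'$. So $\Psi\otimes\Bbbk'$ is injective.
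\end{proof}

\subsection{Spheres with many holes}

Let $\Sigma$ have genus zero, with $k=bn$ and $\bm=\bm'=(1^n)$. Surround each of the $b$ consecutive groups of $n$ simple punctures by a thin horizontal disk. Removing these disks and the two end punctures leaves a sphere with $b+2$ holes. Let $\Sk'$ be its $\GL_n$-skein algebra over $\Bbbk$, in which the loops around the two end punctures are set equal to the corresponding characters in $z$. No other boundary relation is imposed.

For $n\nmid j$, the arcs $E_j=\xi_{j+1}X_j^{-1}\eta_j$ and $F_j=\xi_jX_j^{-1}\eta_{j+1}$ can be isotoped into one of the disks. Up to scalars, they are the monopole operators $\sum_r\mathsf M_{j,r}w_{j,r}^{-1}$ and $\sum_r\overline{\mathsf M}_{j,r}w_{j,r}^{-1}$. Let $\mathcal Z$ be the commutant of these operators and of all the $\delta_i$. It lies in $\pi_1(G)$-degree zero, so the twist does not affect it. The image of $\Sk'$ in $\Sk(\Sigma)$ clearly lies in $\mathcal Z$.

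\begin{theorem}[Theorem~\ref{thm:full}]
The map $\Sk'\to\mathcal Z$ is an isomorphism.
\end{theorem}

\begin{proof}
The bounds in Lemma~\ref{lem:sphere} are attained. Hence $\overline{\Sk}=C$, and $\Sk^+$ is free over $R[z]$. Define $\Sk'^+$ using only the edges $X_0,X_n,\dots,X_{bn}$. Lemma~\ref{lem:tangles} applies to it, without the relations~\eqref{eq:classical}.

\emph{Injectivity.} As in Lemma~\ref{lem:torus}, $\Sk'^+/(\mathfrak m,z)$ is a quotient of $\C[\mathcal N\times\mathfrak{gl}_n^{b-1}\times\mathcal N]^{\GL_n}$, where $\mathcal N$ is the nilpotent cone. Given a point $(X_0,X_n,\dots,X_{bn})$ of this variety, write each $X_{jn}-X_{(j-1)n}$ as a sum of $n$ matrices $\eta_a\xi_a$. The associated matrix $g(u)$ is a point of $\operatorname{Spec}C$, at which every cycle takes the value of its trace. So this ring of invariants injects into $C$. Thus $\Sk'^+\to\Sk^+$ is injective modulo $(\mathfrak m,z)$. Since the target is free, Nakayama's lemma shows that the map is injective. By Lemma~\ref{lem:tangles}(2), so is $\Sk'\to\Sk(\Sigma)$.

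\emph{Positive elements of $\mathcal Z$.} For a tangle $x$, let $\alpha_j(x)$ be the net number of strands leaving $p_j$ minus the net number leaving $p_{j+1}$. Put
\[
\partial_j^+x=\frac{E_jx-q^{-\alpha_j(x)}xE_j}{q-q^{-1}},\qquad\partial_j^-x=\frac{F_jx-q^{-\alpha_j(x)}xF_j}{q-q^{-1}}.
\]
By~\eqref{eq:puncture}, $\Sk^+$ is spanned over $R[z]$ by tangles that use only $X_0$, the $\xi_i$, and the $\eta_i$. Lower $E_j$ or $F_j$ past the endpoints of such a tangle, one at a time. Lemma~\ref{lem:puncture} shows that $\partial_j^\pm$ are twisted derivations, acting on the end segments by
\[
\partial_j^+:\ \eta_{j+1}\mapsto\eta_j,\quad\xi_j\mapsto-q\,\xi_{j+1},\qquad\qquad\partial_j^-:\ \eta_j\mapsto\eta_{j+1},\quad\xi_{j+1}\mapsto-q^{-1}\xi_j,
\]
and by zero on the others. So they preserve each $\Sk^+_\ell$. Modulo $q-1$, together with the grading, they give the standard action of $\mathfrak{gl}_n^b$ on the indices of $\xi$ and $\eta$.

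The submodule $\mathcal Z\cap\Sk^+_\ell$ is saturated, so its reduction modulo $q-1$ embeds in the $\mathfrak{gl}_n^b$-invariants. By complete reducibility and the first fundamental theorem, these invariants are spanned by expressions in which $\eta$ and $\xi$ occur only through the sums $\sum_a\eta_a\xi_a=X_{jn}-X_{(j-1)n}$. Such expressions come from $\Sk'^+$. By Nakayama's lemma, $\mathcal Z\cap\Sk^+_\ell=\Sk'^+_\ell$. As $\mathcal Z$ is graded, $\mathcal Z\cap\cA^+$ lies in $\Sk'$.

\emph{Denominators.} Let $\operatorname{val}_j$ be the least order of vanishing of the coefficients of an element of $\mathcal D$ along $w_{j,1}=0$. Shifts preserve this hyperplane, so $\operatorname{val}_j$ is additive on products. Let $x\in\mathcal Z$, and suppose that $\operatorname{val}_j(x)=-a<0$ for some $j$ with $n\nmid j$. Multiply $x$ by $\delta_j^a$ and by high powers of $z$ and of the other $\delta_i$. By $W$-invariance, we obtain $y\in\cA^+$ with $\operatorname{val}_j(y)=0$. We have $E_jy=q^{-2a}yE_j$, so $\partial_j^+y$ is a nonzero multiple of $yE_j$, and its valuation is $-1$. This contradicts $\partial_j^+y\in\cA^+$.

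Hence $x$ can be moved into $\mathcal Z\cap\cA^+$ using only $z$ and the $\delta_i$ with $n\mid i$. These are units of $\Sk'$, so $x\in\Sk'$.
\end{proof}

\end{document}
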